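\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\1}{\mathbf 1}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Localizing stuck walks and self-attracting diffusions on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Erschler, T\'oth and Werner on stuck walks: for $\alpha\in(\alpha_{L+1},\alpha_L)$, the walk almost surely localizes on exactly $L+2$ sites.
The same method shows that a one-dimensional self-attracting diffusion converges almost surely with no monotonicity assumption on the force, which may have compact support.
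Both proofs obtain a bifurcation property like that of the divergent Bass-Burdzy flow, using a time-dependent change of scale for the diffusion.
\end{abstract}

\maketitle

\section{Introduction and presentation of results}

\subsection*{Stuck walks}
We determine the final behavior of two self-interacting processes on the line. The first is a nearest neighbor walk $(X_t)_{t\in\mathbb N}$ on $\Z$, with $X_0=0$, introduced by Erschler, T\'oth and Werner \cite{ETW}. We call $\{j-1,j\}$ the edge $j$, and write $\ell_t(j)$ for the number of its crossings, in either direction, up to time $t$. Given $\alpha,\beta>0$, the \emph{stream} at the site $j$ is
\[
\Delta_t(j)=-\alpha\ell_t(j-1)+\ell_t(j)-\ell_t(j+1)+\alpha\ell_t(j+2),
\]
and the transitions are
\begin{equation}\label{EqWalk}
\P(X_{t+1}=X_t\pm1\mid\F_t)=\frac{e^{\pm\beta\Delta_t(X_t)}}{2\cosh(\beta\Delta_t(X_t))}.
\end{equation}
So the walk is repelled by the two adjacent edges and attracted by the next two. Let $R'$ be the set of sites visited infinitely often, and set
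\[
\alpha_1=+\infty,\qquad \alpha_L=\Big(1+2\cos\frac{2\pi}{L+2}\Big)^{-1},\quad L\geq2.
\]
This sequence decreases to $1/3$. The following is known.

\begin{thm}[Erschler-T\'oth-Werner \cite{ETW}, Kious \cite{Kious}]\label{ThmKnown}
Let $L\geq1$ and $\alpha\in(\alpha_{L+1},\alpha_L)$. Then $|R'|=L+2$ with positive probability, and $|R'|\in\{L+2,L+3\}$ a.s. If $L=1$, then $|R'|=3$ a.s.
\end{thm}

The first assertion is from \cite{ETW}, where it is conjectured that $|R'|=L+2$ almost surely. The other two are from \cite{Kious}. To our knowledge, the conjecture has remained open for every $L\geq2$.

\subsection*{Self-attracting diffusions}
The second process is the Brownian polymer of Durrett and Rogers \cite{DR},
\begin{equation}\label{EqDiff}
X_t=B_t+\int_0^t\!\!\int_0^s f(X_s-X_u)\,du\,ds,
\end{equation}
where $B$ is a standard Brownian motion. We take $f$ odd, Lipschitz and attractive, meaning that $xf(x)\leq0$. The equation has a unique strong solution, and can be written
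\[
dX_t=dB_t-V_t'(X_t)\,dt,\qquad V_t(x)=\int_0^t\Phi(x-X_s)\,ds,\qquad \Phi(x)=-\int_0^xf.
\]
The function $\Phi$ is even, and non-decreasing on $[0,+\infty)$.

Cranston and Le Jan \cite{CLJ} proved that $X_t$ converges a.s. when $f$ is linear, and also for the sign interaction. Herrmann and Roynette \cite{HR} extended this to bounded monotone forces that are not too flat at the origin, in the sense of \eqref{EqFlat} below. A monotone force cannot decay at infinity, so these results leave out short range attraction, such as $f(x)=-xe^{-x^2}$ or any $f$ with compact support.

\subsection*{Heuristic reduction to a divergent flow}
This subsection only motivates the proofs. For the diffusion, we take the idea of a time-dependent change of scale from the work of Lupu, Sabot and Tarr\`es \cite{LST} on the inversion of the Ray-Knight identity. They observe their self-repelling diffusion through a scale function that evolves with its local time. The position then becomes a martingale. After a change of time, the image of each fixed point solves the equation of Bass and Burdzy \cite{BB},
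\begin{equation}\label{EqBB}
dY_u=\operatorname{sgn}(Y_u-B_u)\,du.
\end{equation}
This flow is divergent: the longer $B$ stays on one side of $Y$, the harder it is to change sides. All trajectories but one end up on one side of $B$. This bifurcation is why the diffusion of \cite{LST} has a limit.

A rule like \eqref{EqBB} is present in both of our models. For \eqref{EqDiff}, the scale function at time $t$ has derivative $e^{2V_t}$, and for $c<y$,
\[
\frac{d}{dt}\big(V_t(y)-V_t(c)\big)=\Phi(y-X_t)-\Phi(c-X_t).
\]
This is non-negative when $X_t$ is to the left of $(c+y)/2$, and non-positive when it is to the right. For \eqref{EqWalk}, the logarithm of the ratio of two consecutive increments of the scale is $-2\beta\Delta_t(j)$. We will find a positive combination of these logarithms, over an interval of $L+2$ edges, which changes only when the walk is near an end of the interval. It always changes so as to keep the walk away from the other end.

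Unlike in \cite{LST}, there is no closed equation for the flow, and we replace it by an inequality. If the scale is normalized at a point, the scale distance from that point to the particle is a supermartingale away from the point. So the particle rarely climbs its own potential. Together with the divergent rule, this forces every crossing of an interval to be fast. After a fast crossing the potential is under control, and the particle has a fair chance of never crossing back.

\subsection*{Statement of the results}

\begin{thm}\label{ThmWalk}
Let $L\geq1$, $\alpha\in(\alpha_{L+1},\alpha_L)$ and $\beta>0$. Almost surely, the walk \eqref{EqWalk} has finite range and $R'$ consists of exactly $L+2$ consecutive sites.
\end{thm}

\begin{thm}\label{ThmDiff}
Let $f$ be odd and Lipschitz, with $xf(x)\leq0$ for all $x$. Assume that for some $r,k>0$,
\begin{equation}\label{EqFlat}
|f(x)|\geq\exp(-|x|^{-k})\qquad\text{for }0<|x|\leq r.
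\end{equation}
Then the solution of \eqref{EqDiff} converges a.s. to a finite limit.
\end{thm}

In both cases $\sup_t|X_t|$ has an exponential tail. Condition \eqref{EqFlat} holds as soon as $f'(0)<0$. Away from the origin, $f$ may vanish or oscillate in any way compatible with its sign. The proofs do not use Theorem \ref{ThmKnown}. We do not treat the critical values $\alpha=\alpha_L$; see Remark \ref{RemCrit}.

\subsection*{Other works on self-interacting processes in dimension one}
Supermartingales built from time-dependent harmonic functions go back to Davis \cite{Davis}. They were used to prove recurrence in \cite{ABGK,CK}. For stuck walks, the role of the linear recursion satisfied by the local times, and of its trigonometric solutions, was found in \cite{ETW}. The control of the streams by the jumps made against them is due to Kious \cite{Kious}, and the discrete half of Lemma \ref{LemSuper} is a supermartingale form of it. What is new here is the bound on the duration of a crossing (Lemmas \ref{LemFastWalk} and \ref{LemFastDiff}) and its use in Proposition \ref{PropBif}.

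Theorem \ref{ThmWalk} is the analogue for stuck walks of Tarr\`es' theorem \cite{Tarres} that the vertex-reinforced random walk localizes on five sites. For self-attracting diffusions in higher dimension see \cite{Raimond}, and for rates of convergence see \cite{HS}. On the repulsive side, where the range is infinite, scaling limits were recently obtained in \cite{KMMP,Yu}.

\subsection*{Organization of the article}
Sections \ref{SecScale} and \ref{SecBif} apply to both models. The first constructs the supermartingales, and the second gives a criterion for bifurcation. We check this criterion for the walk in Section \ref{SecWalk}, and for the diffusion in Section \ref{SecDiff}.

\section{Elementary properties of the normalized scales}\label{SecScale}

Fix an interval $I=[p,q]$, with integer endpoints in the case of the walk. Let $m_t$ be the time spent in $(p,q)$ before $t$. For the walk, $m_t=\#\{s<t: p<X_s<q\}$, which is predictable. Constants $C$ may change from line to line. They may depend on the model and on $q-p$, but not on the position of $I$. Both dynamics are symmetric under reflection, so each statement below has a mirror version.

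For the diffusion, the scale function at time $t$ normalized at $c$ is
\[
S^c_t(x)=\int_c^xe^{2(V_t(y)-V_t(c))}dy.
\]
We average its positive and negative parts over $c$:
\begin{equation}\label{EqSigmaDiff}
\Sigma^\pm_t=2\int_p^q\big(S^c_t(X_t)\big)_\pm\,dc.
\end{equation}
For the walk, the scale with increment $1$ on the edge $j$ has increment $e^{-2\beta\Delta_t(j)}$ on the edge $j+1$. Keeping only this increment, and its mirror image, we set
\begin{equation}\label{EqSigmaWalk}
\Sigma^+_t=e^{-2\beta}\sum_{p<j<q}\1_{X_t>j}\,e^{-2\beta\Delta_t(j)},\qquad
\Sigma^-_t=e^{-2\beta}\sum_{p<j<q}\1_{X_t<j}\,e^{2\beta\Delta_t(j)}.
\end{equation}
In both models $\Sigma^+_t=0$ when $X_t\leq p$, and $\Sigma^-_t=0$ when $X_t\geq q$.

\begin{lemma}\label{LemSuper}
The processes $\Sigma^+_t-m_t$ and $\Sigma^-_t-m_t$ are local supermartingales.
\end{lemma}

\begin{proof}
By symmetry we only consider $\Sigma^+$. For the diffusion, $\Sigma^+_t=F_t(X_t)$ with $F_t(x)=2\int_p^q(S^c_t(x))_+dc$. This function is $\mathcal C^1$ in $t$. Its space derivative
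\[
F_t'(x)=2\int_p^q\1_{c<x}\,e^{2(V_t(x)-V_t(c))}dc
\]
is locally Lipschitz, and $\frac12F_t''-V_t'F_t'=\1_{(p,q)}$ a.e. It\^o's formula gives
\[
d\Sigma^+_t=F_t'(X_t)\,dB_t+dm_t+(\partial_tF_t)(X_t)\,dt.
\]
The last term is non-positive. Indeed, $F_t(X_t)$ only involves pairs $c<y\leq X_t$, and for those $\partial_t(V_t(y)-V_t(c))=\Phi(X_t-y)-\Phi(X_t-c)\leq0$.

For the walk, let $Z_t=\1_{X_t>j}e^{-2\beta\Delta_t(j)}$. If $X_t<j$, then $Z_{t+1}=Z_t=0$. If $X_t>j$, the next step either returns to $j$, or increases $\Delta(j)$ by $\alpha$, or leaves it unchanged. In all three cases $Z_{t+1}\leq Z_t$. If $X_t=j$, the walk steps to the right with probability at most $e^{2\beta\Delta_t(j)}$, and this step decreases $\Delta(j)$ by $1$. Hence $\E[Z_{t+1}\mid\F_t]\leq Z_t+e^{2\beta}\1_{X_t=j}$, and we sum over $j$.
\end{proof}

\begin{lemma}\label{LemMax}
Let $T$ be a stopping time. On $\{T<+\infty\}$, let $(\Sigma_t)_{t\geq T}$ be non-negative and right-continuous, and such that $\Sigma_t-m_t$ is a local supermartingale.
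\begin{enumerate}
\item For all $N,R>0$,
\[
\P\big(\sup\{\Sigma_t: t\geq T,\ m_t-m_T\leq N\}>R\mid\F_T\big)\leq(\Sigma_T+N)/R.
\]
\item If $\Sigma_T=0$, then with conditional probability at least $1/2$, we have $\Sigma_t\leq8(1+m_t-m_T)^2$ for all $t\geq T$.
\item Almost surely, $\sup_{t\geq T}\Sigma_t/(1+m_t-m_T)^2<+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Stop at the last time at which $m_t-m_T\leq N$. This is a stopping time, because $m$ is continuous for the diffusion and predictable for the walk. The stopped process $\Sigma_t+N-(m_t-m_T)$ is a non-negative supermartingale that dominates $\Sigma_t$. This gives (1).

Let $U_i$ be the supremum in (1) for $N=2^i$, $i\geq1$. Then $U_i$ is a.s. finite, and
\[
\P(U_i>2\cdot4^i\mid\F_T)\leq\Sigma_T4^{-i}+2^{-i-1}.
\]
For each $u\geq0$ there is $i\geq1$ with $u\leq2^i\leq2(1+u)$. So (2) follows from a union bound, and (3) from the Borel-Cantelli lemma.
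\end{proof}

\begin{defn}
Let $E\geq3$. A finite time $T$, not necessarily a stopping time, is \emph{$E$-regular} if
\[
\Sigma^-_T\leq e^E\qquad\text{and}\qquad\Sigma^+_t\leq e^E(1+m_t-m_T)^2\quad\text{for all }t\geq T.
\]
\end{defn}

Note that $1+m_t\leq(1+m_T)(1+m_t-m_T)$. By Lemma \ref{LemMax} (3), there is therefore an a.s. finite $K\geq3$ such that
\begin{equation}\label{EqRegular}
\text{every time $T$ is $E$-regular with }E=K+2\log(1+m_T),
\end{equation}
and such that the mirror statement holds as well.

\section{A criterion for bifurcation}\label{SecBif}

\begin{defn}
The interval $I$ is a \emph{barrier} if there is a constant $C$ such that for all $E\geq3$ and all stopping times $T$, on the event $\{T<+\infty,\ X_T=p,\ \Sigma^-_T\leq e^E\}$,
\begin{equation}\label{EqBarrier}
\P(X\text{ never hits $q$ after }T\mid\F_T)\geq\exp(-CE^{12}).
\end{equation}
\end{defn}

Let $\tau_1$ be the first hitting time of $q$, $\tau_2$ the next hitting time of $p$, $\tau_3$ the next hitting time of $q$, and so on.

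\begin{prop}\label{PropBif}
(1) If all the intervals of a given length are barriers, with the same constant, then $\sup_tX_t$ has an exponential tail.

(2) If $I$ is a barrier, then a.s. either one of the $\tau_i$ is infinite, or $m_{\tau_{i+1}}-m_{\tau_i}>(\log i)^5$ for infinitely many $i$.
\end{prop}

\begin{proof}
(1) Let $p>0$ and let $T$ be the first hitting time of $p$. For the diffusion, $V_T$ is non-decreasing on $[p,+\infty)$, so $\Sigma_T^-\leq(q-p)^2$. For the walk, $\Delta_T(j)\leq0$ for all $j>p$, so $\Sigma^-_T\leq q-p$. By \eqref{EqBarrier}, given $\F_T$, the process never hits $q$ with a probability bounded below independently of $p$. We apply this to consecutive intervals.

(2) For odd $i$, set $N_i=(\log i)^5$ and
\[
A_i=\{\tau_{i+2}=+\infty\}\cup\{\tau_{i+1}<+\infty,\ m_{\tau_{i+1}}-m_{\tau_i}>N_i\}\in\F_{\tau_{i+2}}.
\]
If $\tau_i=+\infty$, then $A_i$ holds. Otherwise $\Sigma^-_{\tau_i}=0$. By Lemma \ref{LemMax} (1), with conditional probability at least $1/2$, one of the following then occurs:
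\[
\tau_{i+1}=+\infty,\qquad m_{\tau_{i+1}}-m_{\tau_i}>N_i,\qquad \Sigma^-_{\tau_{i+1}}\leq2N_i.
\]
In the first two cases $A_i$ holds. In the third we apply \eqref{EqBarrier} at time $\tau_{i+1}$, with $E=\log(2N_i)$. Thus for large $i$,
\[
\P(A_i\mid\F_{\tau_i})\geq\tfrac12\exp\big(-C(\log\log i)^{12}\big).
\]
The right-hand side is not summable. By L\'evy's conditional Borel-Cantelli lemma, a.s. infinitely many $A_i$ occur.
\end{proof}

The second alternative in (2) will be excluded by \eqref{EqRegular} and the following observation.

\begin{lemma}\label{LemGrowth}
Let $(a_i)$ be non-negative and non-decreasing, with $a_{i+1}-a_i\leq K'(1+\log(1+a_i))^4$ for some $K'$ and all $i$. Then $a_{i+1}-a_i\leq(\log i)^5$ for all large $i$.
\end{lemma}

\begin{proof}
We have $a_{i+1}-a_i=O(\sqrt{1+a_i})$, so $\sqrt{1+a_i}$ has bounded increments. Hence $a_i=O(i^2)$, and $a_{i+1}-a_i=O((\log i)^4)$.
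\end{proof}

\section{Localization of the stuck walk}\label{SecWalk}

Set $n=L+2$, and write $\alpha=(1+2\cos\omega)^{-1}$ with $\omega\in(0,2\pi/3)$. The assumption $\alpha\in(\alpha_{L+1},\alpha_L)$ becomes
\begin{equation}\label{EqOmega}
\omega n<2\pi<\omega(n+1).
\end{equation}
We state the results for $I=[0,n]$. The starting point of the walk plays no role, so they hold for all translates of $I$, with the same constants.

For $x:\Z\to\R$, let
\[
\D x(j)=-\alpha x(j-1)+x(j)-x(j+1)+\alpha x(j+2),
\]
so that $\Delta_t=\D\ell_t$. The characteristic polynomial of $\D$ is $(z-1)(\alpha(z^2+z+1)-z)$, with roots $1$ and $e^{\pm i\omega}$. Hence $\D$ annihilates every function $j\mapsto\sin(\omega(j-s)/2)\sin(\omega(j-s')/2)$. We will use
\[
w(j)=\sin\frac{\omega j}2\,\sin\frac{\omega(n-j)}2,\qquad
G(j)=\sin\frac{\omega j}2\,\sin\frac{\omega(j+1)}2.
\]
By \eqref{EqOmega}, both are positive on $\{1,\dots,n-1\}$. Moreover $w(0)=w(n)=0$, $G(-1)=G(0)=0$, and
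\[
w(-1)=w(n+1)=-\sin\frac\omega2\,\sin\frac{\omega(n+1)}2>0.
\]
For finitely supported $v$, summation by parts gives
\begin{equation}\label{EqParts}
\sum_jv(j)\D x(j)=\sum_ex(e)\big(\alpha v(e-2)-v(e-1)+v(e)-\alpha v(e+1)\big).
\end{equation}
The coefficient of $x(e)$ is $-\D v(e-1)$. The next identity, applied to $x=\ell_t$, is the divergent rule announced in the introduction.

\begin{lemma}\label{LemRule}
For every $x:\Z\to\R$,
\begin{equation}\label{EqRule}
\sum_{j=1}^{n-1}w(j)\D x(j)=\alpha w(-1)\big(x(n)-x(1)\big)+\alpha w(1)\big(x(n+1)-x(0)\big).
\end{equation}
\end{lemma}

\begin{proof}
Take $v=w\1_{\{0,\dots,n\}}$ in \eqref{EqParts}. For $2\leq e\leq n-1$, the four values of $v$ involved are those of $w$, so the coefficient of $x(e)$ vanishes. For $e=1$ the term $\alpha w(-1)$ is missing, so the coefficient is $-\alpha w(-1)$. For $e=0$ it is $-\alpha w(1)$. The cases $e=n$ and $e=n+1$ are symmetric, and all other coefficients vanish.
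\end{proof}

From \eqref{EqSigmaWalk} we read, for $p<j<q$,
\begin{equation}\label{EqStream}
\Delta_t(j)\geq-1-\frac{\log\Sigma^+_t}{2\beta}\ \text{ if }j<X_t,\qquad
\Delta_t(j)\leq1+\frac{\log\Sigma^-_t}{2\beta}\ \text{ if }j>X_t.
\end{equation}

\begin{lemma}\label{LemFastWalk}
There is a constant $C_0$ with the following property. Let $T$ be an $E$-regular time with $X_T=0$, and let $T'$ be the first hitting time of $n$ after $T$. If $T'<+\infty$, then $m_{T'}-m_T\leq C_0E$.
\end{lemma}

\begin{proof}
Let $\mu=m_{T'}-m_T$ and $x=\ell_{T'}-\ell_T$. Then $x\geq0$, $x(n)=1$ and $x(n+1)=0$. By \eqref{EqStream} at the times $T$ and $T'$,
\[
\D x(j)=\Delta_{T'}(j)-\Delta_T(j)\geq-H\quad\text{for }1\leq j\leq n-1,\qquad H=C\big(E+\log(1+\mu)\big)\geq1.
\]
We rewrite \eqref{EqRule} as
\[
\sum_{j=1}^{n-1}w(j)\big(\D x(j)+H\big)+\alpha w(-1)x(1)+\alpha w(1)x(0)=\alpha w(-1)+H\sum_{j=1}^{n-1}w(j).
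\]
Every term on the left is non-negative. Therefore $x(0)$, $x(1)$ and all the $|\D x(j)|$, $1\leq j\leq n-1$, are at most $CH$.

Next, the linear map
\[
(x(0),\dots,x(n+1))\longmapsto\big(x(0),x(1),x(n),\D x(1),\dots,\D x(n-1)\big)
\]
is injective. Indeed, an element of its kernel is determined by $x(2)$ through the recursion $\D x=0$, so it is a multiple of $e\mapsto G(e-1)$. It vanishes at $n$ while $G(n-1)>0$, so it is zero.

It follows that $x(e)\leq CH$ for $1\leq e\leq n$. Each step counted in $\mu$ crosses one of these edges. So $\mu\leq C(E+\log(1+\mu))$, which implies $\mu\leq C_0E$.
\end{proof}

\begin{lemma}\label{LemBarrierWalk}
The interval $[0,n]$ is a barrier.
\end{lemma}

\begin{proof}
Let $T$ be a stopping time with $X_T=0$ and $\Sigma^-_T\leq e^E$, and let $A=\lfloor C_0E\rfloor+1$. Consider the event that the walk steps to the left at each of its first $A$ visits to the site $1$ after $T$, or at all of them if there are fewer.

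As long as the walk does so, $\ell(2)$ and $\ell(3)$ do not change, $\ell(1)$ increases by at most $2A$, and $\ell(0)$ can only increase. By \eqref{EqStream} at time $T$, the stream at $1$ is then at most $CE$ at each of these visits. Each required step thus has conditional probability at least $e^{-CE}$, and the event has conditional probability at least $e^{-CE^2}$.

On this event, if there are fewer than $A$ visits, the walk never hits $n$. Otherwise let $T_A$ be the time just after the $A$-th visit. Then $X_{T_A}=0$, $m_{T_A}-m_T=A$, and $\Sigma^+=0$ on $[T,T_A]$. By Lemma \ref{LemMax} (2) at time $T_A$, and since $e^E\geq8$, the time $T$ is $E$-regular with conditional probability at least $1/2$. In that case the walk never hits $n$, by Lemma \ref{LemFastWalk}, because $A>C_0E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmWalk}]
By Lemma \ref{LemBarrierWalk}, Proposition \ref{PropBif} (1) and symmetry, the range is a.s. finite. So $R'$ is an interval of at least two sites, in which the walk eventually stays.

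\emph{At most $n$ sites.} Suppose that both ends of a given translate of $[0,n]$ are visited infinitely often, so that all the $\tau_i$ are finite. By \eqref{EqRegular}, Lemma \ref{LemFastWalk} and their mirror versions, a.s. on this event,
\[
m_{\tau_{i+1}}-m_{\tau_i}\leq C_0\big(K+2\log(1+m_{\tau_i})\big)\qquad\text{for all }i.
\]
By Lemma \ref{LemGrowth}, these increments are eventually at most $(\log i)^5$. By Proposition \ref{PropBif} (2), the event has probability zero. There are countably many translates, so $|R'|\leq n$ a.s.

\emph{At least $n$ sites.} This part is already contained in Theorem \ref{ThmKnown}; we include a short proof. Up to translation, suppose that $R'=\{0,\dots,d\}$ with $1\leq d\leq n-2$. Then $\ell_t(e)$ is bounded for $e\notin\{1,\dots,d\}$.

Take $v(j)=G(d-j)\1_{0\leq j\leq d+1}$ in \eqref{EqParts}, and note that $v(d)=v(d+1)=0$. The coefficient of $\ell_t(e)$ vanishes for $2\leq e\leq d$, and equals $-\alpha G(d+1)$ for $e=1$. Hence
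\begin{equation}\label{EqLower}
\sum_{j=0}^{d-1}G(d-j)\Delta_t(j)+\alpha G(d+1)\ell_t(1)=O(1).
\end{equation}
All the coefficients are positive, since $d+1\leq n-1$.

Now let $t\to+\infty$ along the visits to $d$. By \eqref{EqStream} and Lemma \ref{LemMax} (3) for the interval $[-1,d]$, we have $\Delta_t(j)\geq-O(\log t)$ for $0\leq j\leq d-1$. By \eqref{EqLower}, $\ell_t(1)$ and all these $|\Delta_t(j)|$ are $O(\log t)$. Solving the definition of $\Delta_t(j)$ for $\ell_t(j+2)$, successively for $j=0,\dots,d-2$, we get $\ell_t(e)=O(\log t)$ for $1\leq e\leq d$. This contradicts $\sum_e\ell_t(e)=t$.
\end{proof}

\begin{rem}\label{RemCrit}
At a critical value $\alpha=\alpha_L$ we have $\omega n=2\pi$, so $G(n-1)=0$. The linear map in the proof of Lemma \ref{LemFastWalk} then has a kernel, and the argument no longer bounds the duration of a crossing.
\end{rem}

\section{Convergence of the self-attracting diffusion}\label{SecDiff}

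Let $\Lambda$ be the Lipschitz constant of $f$, and let $\varphi(\delta)=\exp(-\delta^{-k})$. We only consider intervals $I=[p,q]$ of length at most $r$. For $[y-2\eta,y]\subset I$, the role of the streams is played by
\[
\Gamma_t(y,\eta)=\frac1\eta\int_{y-\eta}^yV_t(z)\,dz-\frac1\eta\int_{y-2\eta}^{y-\eta}V_t(z)\,dz.
\]
Restrict the double integrals in \eqref{EqSigmaDiff} to pairs with one point in each half of $[y-2\eta,y]$. Jensen's inequality then gives
\begin{equation}\label{EqJensen}
\Gamma_t(y,\eta)\leq\tfrac12\log(\Sigma^+_t/\eta^2)\ \text{ if }X_t\geq y,\qquad
\Gamma_t(y,\eta)\geq-\tfrac12\log(\Sigma^-_t/\eta^2)\ \text{ if }X_t\leq y-2\eta.
\end{equation}
The derivative $\partial_t\Gamma_t(y,\eta)$ is $\eta$ times an average of $\Phi'(z-X_t)$ over $z\in[y-2\eta,y]$. Hence, for $\delta\geq4\eta$,
\begin{equation}\label{EqRise}
\partial_t\Gamma_t(y,\eta)\geq
\begin{cases}
0&\text{if }X_t\leq y-2\eta,\\
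\eta\varphi(\delta/2)&\text{if }p\leq X_t\leq y-\delta,\\
-2\Lambda\eta^2&\text{if }y-2\eta\leq X_t\leq y.
\end{cases}
\end{equation}
The second line uses \eqref{EqFlat}, since in that case $z-X_t\in[\delta/2,r]$.

The next lemma is a statement about continuous paths. Its proof shows that, once a long time has been spent in $I$, each further small advance requires a much longer time.

\begin{lemma}\label{LemFastDiff}
Let $o\in(p,q)$. There is $C_1\geq1$, depending only on $f$ and $q-o$, with the following property. Let $T$ be an $E$-regular time with $X_T\leq o$, and let $T_y$ be the first hitting time of $y$ from $T$ on. If $T_q<+\infty$, then $m_{T_o}-m_T<C_1E^4$.
\end{lemma}

\begin{proof}
For $y\in[o,q]$ let $\mu(y)=m_{T_y}-m_T$, a finite non-decreasing function of $y$. Set
\[
\mu_0=\max(E^4,C_1),\qquad\delta(u)=2(\log u)^{-1/(2k)}.
\]
We claim that, if $C_1$ is large enough,
\begin{equation}\label{EqContract}
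u=\mu(y)\geq\mu_0\ \text{ and }\ y-\delta(u)\geq o\quad\Longrightarrow\quad\mu(y-\delta(u))\leq u^{7/8}.
\end{equation}

Write $\delta=\delta(u)$ and take $\eta=u^{-1/2}$, which is at most $\delta/4$ for large $C_1$. We have $X_T\leq y-2\eta$. By \eqref{EqJensen} and the regularity of $T$,
\[
\Gamma_{T_y}(y,\eta)-\Gamma_T(y,\eta)\leq E+2\log(1+u).
\]
During $[T,T_y]$ the path stays below $y$. It spends a time at least $\mu(y-\delta)$ in $[p,y-\delta]$, and at most $u$ in $[y-2\eta,y]$. By \eqref{EqRise},
\[
\Gamma_{T_y}(y,\eta)-\Gamma_T(y,\eta)\geq\eta\varphi(\delta/2)\mu(y-\delta)-2\Lambda.
\]
Now $\varphi(\delta/2)=e^{-\sqrt{\log u}}$ and $E\leq u^{1/4}$. So, for large $C_1$,
\[
\mu(y-\delta)\leq u^{1/2}e^{\sqrt{\log u}}\big(u^{1/4}+2\log(1+u)+2\Lambda\big)\leq u^{7/8},
\]
which proves \eqref{EqContract}.

Set $y_0=q$, and $y_{i+1}=y_i-\delta(\mu(y_i))$ as long as $\mu(y_i)\geq\mu_0$. We check by induction that these points stay in $[o,q]$. Suppose that $y_0,\dots,y_i$ are in $[o,q]$ and that $\mu(y_i)\geq\mu_0$. By \eqref{EqContract}, $\log\mu(y_{i-l})\geq(8/7)^l\log\mu_0$ for $0\leq l\leq i$. Therefore, for large $C_1$,
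\[
q-y_{i+1}\leq2(\log C_1)^{-1/(2k)}\sum_{l\geq0}(7/8)^{l/(2k)}\leq q-o.
\]
By \eqref{EqContract} again, the sequence stops after finitely many steps, at a point $y_i\geq o$ with $\mu(y_i)<\mu_0$. Thus $\mu(o)<\mu_0\leq C_1E^4$.
\end{proof}

\begin{lemma}\label{LemBarrierDiff}
Every interval of length at most $r$ is a barrier, with a constant that depends only on $f$ and on its length.
\end{lemma}

\begin{proof}
Let $T$ be a stopping time with $X_T=p$ and $\Sigma^-_T\leq e^E$. We argue conditionally on $\F_T$. Let $o$ be the midpoint of $I$, let $A=C_1E^4$, and let $\theta$ be the first time at which $m_t-m_T=A$, possibly infinite. For $M>0$ to be chosen, let $\Q$ have density
\[
Z=\exp\Big(-M\int_T^\theta\1_{(p,q)}(X_t)\,dB_t-\tfrac12M^2(m_\theta-m_T)\Big)
\]
with respect to $\P$. The stochastic integral has quadratic variation at most $M^2A$. So $\Q$ is a probability measure, and $\E[Z^2\mid\F_T]\leq e^{M^2A}$.

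By Girsanov's theorem, under $\Q$ and after $T$, the process moves in the potential
\[
\widetilde V_t=V_t+M\1_{t<\theta}\,h,\qquad h(x)=(x\vee p)\wedge q.
\]
Define $\widetilde\Sigma^+$ by \eqref{EqSigmaDiff}, with $\widetilde V$ in place of $V$. Since $h$ is non-decreasing, $\widetilde\Sigma^+\geq\Sigma^+$, and the jump of $\widetilde\Sigma^+$ at $\theta$ is non-positive. Before and after $\theta$, the proof of Lemma \ref{LemSuper} applies unchanged. Thus $\widetilde\Sigma^+-m$ is a local supermartingale under $\Q$. By Lemma \ref{LemMax} (2), the event
\[
\widetilde\Sigma^+_t\leq8(1+m_t-m_T)^2\quad\text{for all }t\geq T
\]
has $\Q$-probability at least $1/2$. On this event, $T$ is $E$-regular.

Suppose that this event holds and that $X$ hits $q$ after $T$. By Lemma \ref{LemFastDiff}, $m_{T_o}-m_T<A$, so $T_o<\theta$. Take $\eta=(o-p)/2$. The first bound of \eqref{EqJensen}, applied to $\widetilde V_{T_o}$, gives
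\[
\Gamma_{T_o}(o,\eta)+M\eta\leq\tfrac12\log\big(8(1+A)^2/\eta^2\big).
\]
The second bound of \eqref{EqJensen} at time $T$, together with \eqref{EqRise}, gives
\[
\Gamma_{T_o}(o,\eta)\geq-\tfrac12\log(e^E/\eta^2)-2\Lambda\eta^2A.
\]
These two inequalities are incompatible if $M=CA$ with $C$ large enough.

With this choice of $M$, the event $\mathcal N$ that $X$ never hits $q$ after $T$ satisfies $\Q(\mathcal N\mid\F_T)\geq1/2$. By the Cauchy-Schwarz inequality,
\[
\P(\mathcal N\mid\F_T)\geq\tfrac14e^{-M^2A}\geq\exp(-CE^{12}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmDiff}]
By Lemma \ref{LemBarrierDiff}, Proposition \ref{PropBif} (1) and symmetry, the path is a.s. bounded. It remains to show that each interval $I=[p,q]$ with rational endpoints and length at most $r$ is a.s. crossed finitely many times.

Choose $I'=[p',q']$ with $p<p'<q'<q$. Let $\tau_i'$ be the alternate hitting times of $q'$ and $p'$, and keep the notation $m_t$ for the time spent in $I$. Suppose that $I$ is crossed infinitely often. Then all the $\tau'_i$ are finite, and both $p$ and $q$ are hit after each of them.

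If $X_{\tau'_i}=p'$, we apply Lemma \ref{LemFastDiff} to $I$, with $T=\tau'_i$ and $o=q'$. If $X_{\tau'_i}=q'$, we apply its mirror version, with $o=p'$. By \eqref{EqRegular}, we get a.s., for a constant $C$ depending on $I$ and $I'$,
\[
m_{\tau'_{i+1}}-m_{\tau'_i}\leq C\big(K+2\log(1+m_{\tau'_i})\big)^4\qquad\text{for all }i.
\]
By Lemma \ref{LemGrowth}, these increments are eventually at most $(\log i)^5$. The same bound then holds for the time spent in $I'$ between $\tau'_i$ and $\tau'_{i+1}$. Since $I'$ is a barrier, Proposition \ref{PropBif} (2) shows that this has probability zero. Hence $\liminf X_t=\limsup X_t$ a.s.
\end{proof}

\end{document}
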